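\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mes}{\mathrm{mes}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cO}{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[ ]{Wannier--Stark localization on $\Z^2$ for arbitrary bounded potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove pure point spectrum and dynamical localization for the Stark operator on $\Z^2$ with an \textit{arbitrary} bounded potential, for almost every direction of the field, provided that one component of the field exceeds $4$. If the potential tends to zero, at any rate, every field strength is allowed.
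\end{abstract}

\maketitle

\section{Introduction and main results}

A constant electric field localizes a particle on a one-dimensional lattice. The resolvent is compact, so no bounded perturbation can create continuous spectrum. Decay estimates are known for perturbed, long-range and few-body models \cite{dop,sw,dhlv}. In two dimensions the potential is almost constant along a line, and for irrational directions of the field the unperturbed eigenvalues are dense in $\R$. Dense point spectrum is fragile: even a rank one perturbation can destroy it \cite{dms}. The classical tool for proving that it persists is KAM theory \cite{cr,bls,po}, which needs small perturbations with special structure.

Recently Gao, Li and Sun \cite{gls} raised the question of the stability of Wannier--Stark localization on $\Z^2$. They proved it by KAM, for most directions, when the potential is small and decays like $(\log|n|)^{-s}$ with $s>1$. They left open what happens for more slowly decaying and for non-decaying potentials. In this paper we treat all decaying potentials at every field strength, and all bounded potentials above an explicit strength that does not depend on the potential.

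Let $X=(X_1,X_2)$ be the position operator on $\ell^2(\Z^2)$ and let $\Delta$ be the adjacency operator. We consider
\begin{equation}\label{op}
H=\Delta+F\cdot X+W,\qquad F\in\R^2,
\end{equation}
where $W:\Z^2\to\R$ is bounded. Set $|n|=\max_i|n_i|$ and $\langle n\rangle=1+|n|$. We call an operator $H$ \textit{localized} if
\begin{itemize}
\item[(L1)] its spectrum is pure point, and each eigenfunction $\psi$ satisfies $|\psi(n)|\le C_{\psi,\sigma}e^{-|n|^\sigma}$ for every $\sigma<1$;
\item[(L2)] $\sup_t\|\langle X\rangle^se^{-itH}\phi\|<\infty$ for every $s>0$ and every exponentially decaying $\phi$.
\end{itemize}

\begin{thm}\label{mthm}
Let $W$ be bounded, let $\omega(W)=\limsup_{|n|\to\infty}|W(n+(1,0))-W(n)|$, and let $r>0$. The operator \eqref{op} is localized for almost every $F$ on the circle $F_1^2+F_2^2=r^2$ that satisfies at least one of the conditions
$$\mathrm{(i)}\ \max(|F_1|,|F_2|)>4,\qquad\qquad \mathrm{(ii)}\ |F_1F_2|>2\pi\,\omega(W).$$
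In particular, almost every direction is allowed if $r>4\sqrt2$, and also if $W(n)\to0$ and $r$ is arbitrary.
\end{thm}

This follows from a more general statement. A matrix $A$ is \textit{short range} if $|A(n,m)|\le Ce^{-\rho|n-m|}$ for some $C,\rho>0$. Let $I$ be a compact interval and let $A_\alpha$, $\alpha\in I$, be self-adjoint operators with
\begin{equation}\label{sr}
|A_\alpha(n,m)|+\frac{|A_\alpha(n,m)-A_\beta(n,m)|}{|\alpha-\beta|}\le C_0e^{-\rho|n-m|}\qquad(\alpha\ne\beta).
\end{equation}
Define
\begin{equation}\label{gen}
H_\alpha=\alpha X_1+X_2+A_\alpha,\qquad J_\alpha=i[X_1,A_\alpha],\qquad
v=\limsup_{|n_1|\to\infty}\ \sup_{n_2,\alpha}\ |J_\alpha|(n,n),
\end{equation}
where $|J|=(J^2)^{1/2}$. Thus $v$ is a mean horizontal speed. It does not depend on the diagonal of $A_\alpha$.

\smallskip
{\bf Example.} Let $A=(\Delta+W)/F_2$. Then $J$ acts in each row as a Fourier multiplier of modulus $2|\sin k|/|F_2|$, so $v=4/(\pi|F_2|)$. The same holds if $\Delta$ carries arbitrary magnetic phases, since in each row they can be removed by a diagonal unitary.

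\begin{thm}\label{gthm}
If $v<1/\pi$, then $H_\alpha$ is localized for almost every $\alpha\in I$.
\end{thm}

Theorem \ref{gthm} is sharp in three respects: the decay cannot be made exponential, some restriction on $v$ is needed, and the statement fails in every dimension $d\ge3$. In the next theorem $A$ is self-adjoint, short range, and independent of $\alpha$ and $F_1$.

\begin{thm}\label{sharp}
\begin{enumerate}
\item[(a)] There is $A$ with $v<1/\pi$ such that, for almost every $\alpha\in[0,1]$, $H_\alpha$ has an eigenfunction with $\limsup_{|n|\to\infty}|n|^{-1}\log|\psi(n)|=0$.
\item[(b)] There is $A$ such that $H_\alpha$ has nonempty continuous spectrum for every $\alpha\in[-1,1]$.
\item[(c)] Let $d\ge3$ and fix $F_2,\dots,F_d$ with $F_3/F_2$ irrational. For every bounded interval $I$ and every $\epsilon>0$ there is $A$ on $\ell^2(\Z^d)$, with $\|A\|+\|[X_1,A]\|\le\epsilon$, such that $F\cdot X+A$ has nonempty continuous spectrum for every $F_1\in I$.
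\end{enumerate}
\end{thm}

{\bf Remarks}
\begin{enumerate}
\item Some directions must be excluded. For $F_1=0$ and $W=0$ the spectrum of \eqref{op} is absolutely continuous and equals $F_2\Z+[-2,2]$. It has gaps exactly when $|F_2|>4$, which explains the constant in (i).
\item By the Example, part (i) holds in an arbitrary magnetic field. For a uniform magnetic field, pure point spectrum in irrational directions was conjectured in \cite{kcm}.
\item Under its stronger hypotheses, \cite{gls} gives uniform exponential decay, which is more than (L1).
\item The perturbations in Theorem \ref{sharp} are not potentials, and in (b) and (c) only one component of the field varies. We do not decide whether \eqref{op} is localized for all bounded $W$ when both (i) and (ii) fail.
\end{enumerate}

The main difficulty is that $W$ has no structure. Semi-algebraic methods allow a fixed background only if it has low complexity \cite{bk}. Moreover, we have no large deviation estimate. A distant part of the lattice matters only for a narrow range of directions, and the background there may be adapted to that range. Instead we show that a vertical strip blocks propagation with a \textit{fixed positive} probability. This follows from an exact formula for an energy average of a determinant, and it is where $1/\pi$ enters. Strips at lacunary distances then behave like independent trials, so one of them blocks.

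We use several known ideas. The exponential weights are those of Combes and Thomas \cite{ct}. The energy average is in the spirit of Herman's subharmonicity argument \cite{he} and of the bounds on the set of energies with small Lyapunov exponent in \cite{ds,ss}. Removing frequencies along lacunary scales, simultaneously for all energies, is a technique of Bourgain \cite{gafa} and of Jitomirskaya, Liu and Shi \cite{jls}. We need only an elementary form of it. The final two-box argument is that of von Dreifus and Klein \cite{dk}.

Section 2 introduces the notation and the notion of a barrier. Section 3 contains the one-scale estimate, Theorem \ref{one}. In Section 4 we combine the scales and prove Theorems \ref{gthm} and \ref{mthm}. Theorem \ref{sharp} is proved in Section 5.

\section{Preparations}

\subsection{Notation}
We write $\|\cdot\|_1$ and $\|\cdot\|_{HS}$ for the trace and Hilbert--Schmidt norms. For $\Lambda\subset\Z^2$, $1_\Lambda$ is the coordinate projection and $Y_\Lambda$ is the restriction of an operator $Y$ to $\ell^2(\Lambda)$. The Green's function $G_\Lambda=(H_{\alpha,\Lambda}-E)^{-1}$ is extended by zero. Constants $C,c>0$ may depend on $I$, on the family $A_\alpha$ and on parameters already fixed. They never depend on the scale, on $\alpha$ or on $E$.

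In Sections 3 and 4 we assume $v<1/\pi$. Fix $\kappa>0$ such that
$$q:=\pi(v+3\kappa)<1.$$
For $0<\eta<\rho/2$ write $e^{\eta X_1}A_\alpha e^{-\eta X_1}=A'_\alpha+iK_\alpha$, where
$$A'_\alpha(n,m)=\cosh(\eta(n_1-m_1))A_\alpha(n,m),\qquad K_\alpha(n,m)=-i\sinh(\eta(n_1-m_1))A_\alpha(n,m).$$
Both operators are self-adjoint, bounded and Lipschitz in $\alpha$, and $A'_\alpha$ has the same diagonal as $A_\alpha$. Since $K_\alpha=-\eta J_\alpha+O(\eta^3)$, we can fix $\eta$ so that
\begin{equation}\label{eta}
\|K_\alpha+\eta J_\alpha\|\le\eta\kappa/2\qquad(\alpha\in I).
\end{equation}
Finally, set
$$p=\frac{1-q}4,\qquad \gamma=p\eta,\qquad \tau=\frac1{2+2\max_{\alpha\in I}|\alpha|}.$$

\subsection{Generalized eigenfunctions}
Let $\|\psi\|_*=\|\langle X\rangle^{-2}\psi\|$. A \textit{generalized eigenfunction} is a pointwise solution of $H_\alpha\psi=E\psi$ with $E\in\R$ and $0<\|\psi\|_*<\infty$. The spectral measures of $H_\alpha$ are carried by the set of $E$ for which such a solution exists \cite{be}. A solution in $\ell^2$ lies in the domain of $H_\alpha$. Hence the spectrum is pure point if all generalized eigenfunctions are in $\ell^2$. For every orthonormal system $\{\psi_j\}$,
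\begin{equation}\label{onb}
\sum_j\|\psi_j\|_*^2\le\sum_n\langle n\rangle^{-4}<\infty.
\end{equation}

The next lemma uses only \eqref{sr}.

\begin{lem}\label{forb}
Every generalized eigenfunction satisfies
$$|\psi(n)|\le C\langle n\rangle^2e^{-c|\alpha n_1+n_2-E|}\|\psi\|_*.$$
\end{lem}
\begin{proof}
Let $m$ maximize $e^{-\rho|m-n|/2}|\psi(m)|$. Then $\psi(m)\ne0$, and $|\psi(m')|\le e^{\rho|m'-m|/2}|\psi(m)|$ for all $m'$. The equation at $m$ gives $|\alpha m_1+m_2-E|\le C$, so $|\alpha n_1+n_2-E|\le C+C|m-n|$. It remains to note that
$$|\psi(n)|\le e^{-\rho|m-n|/2}\langle m\rangle^2\|\psi\|_*\le C\langle n\rangle^2e^{-\rho|m-n|/4}\|\psi\|_*.\qedhere$$
\end{proof}

\subsection{Boxes and barriers}
Let $T$ be a large power of $2$, and set
$$M=\lceil(\log T)^6\rceil,\qquad\delta=(\log T)^{-4}.$$
A \textit{box} is a set $([a,b]\times[-T^3,T^3])\cap\Z^2$ with integers $-T^2\le a\le b\le T^2$. We call $E$ \textit{nonresonant} for a box $\Lambda$ if $\dist(E,\sigma(H_{\alpha,\Lambda}))\ge T^{-20}$, and \textit{resonant} otherwise. For an integer $R$ with $T^{1/4}\le|R|\le T^{3/2}$, let $B(R)$ be the box with columns
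$$R\le n_1<R+N,\qquad N=\lfloor|R|/M\rfloor.$$
We call $N$ its width.

\begin{defn}
The box $B=B(R)$ is a barrier for $(\alpha,E)$ if either $E$ is resonant for $B$, or
\begin{equation}\label{bar}
\|e^{\eta X_1}G_Be^{-\eta X_1}\|\le e^{(\eta-\gamma)N}.
\end{equation}
\end{defn}
By taking adjoints, \eqref{bar} also holds with the two exponential weights interchanged. Resonances will be removed separately in Section 4.

\section{Determinant estimates and existence of barriers}

\begin{lem}\label{mat}
Let $S,K,\Gamma$ be Hermitian matrices with $\Gamma>0$ and $-\Gamma\le K\le\Gamma$. Then $|\det(S+iK)|\le|\det(S+i\Gamma)|$. If $S+iK$ is invertible, then
$$\|(S+iK)^{-1}\|\le3\|\Gamma^{-1}\|\,\frac{|\det(S+i\Gamma)|}{|\det(S+iK)|}.$$
\end{lem}
\begin{proof}
After multiplying on both sides by $\Gamma^{-1/2}$, we may assume $\Gamma=1$. Put $Y=(1-K)/2$, so that $0\le Y\le1$ and $S+iK=S+i-2iY$. Let $Z=(S+i)^{-1}$ and
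$$Q=1-2iY^{1/2}ZY^{1/2}=(1-Y)+Y^{1/2}(S-i)(S+i)^{-1}Y^{1/2}.$$
The matrix $(S-i)(S+i)^{-1}$ is unitary, so $\|Q\|\le1$ by the Cauchy--Schwarz inequality. Also $\det Q=\det(S+iK)/\det(S+i)$. This proves the first claim.

All singular values of $Q$ are at most $1$, so $\|Q^{-1}\|\le|\det Q|^{-1}$. The second claim now follows from $\|Z\|\le1$ and
$$(S+iK)^{-1}=Z+2iZY^{1/2}Q^{-1}Y^{1/2}Z.\qedhere$$
\end{proof}

Fix $B=B(R)$ and $\alpha_0\in I$. On $\ell^2(B)$ define
$$D=\alpha_0X_1+X_2,\qquad H^0=D+A_{\alpha_0,B},\qquad S^0=D+A'_{\alpha_0,B},\qquad\Gamma=\eta(|J_{\alpha_0}|+\kappa)_B.$$
Then $\eta\kappa\le\Gamma\le C$, and $\Gamma(n,n)\le\eta(v+2\kappa)$ for large $T$. In each column the entries of $D$ form a progression with step $1$. Therefore, for $\theta\in\R$ and $y>0$,
\begin{equation}\label{cols}
\sum_{n\in B}\frac y{(D(n)-\theta)^2+y^2}\le N\Big(\pi+\frac1y\Big),\qquad\|(D-\theta+i)^{-1}\|_1\le CN\log T.
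\end{equation}
Let $\lambda_k$ be the eigenvalues of $H^0$, and set
$$\Psi(\theta)=\log\frac{|\det(S^0-\theta+i\Gamma)|}{|\det(H^0-\theta)|},\qquad\Xi(\theta)=\sum_k\frac{\delta^2}{(\lambda_k-\theta)^2+\delta^2}.$$

\begin{lem}\label{avg}
We have $\Psi\ge0$. There is a constant $L$ such that, for large $T$ and every interval $\Theta$ of length $L$,
$$\frac1L\int_\Theta\Psi\le q\eta N,\qquad\int_\Theta\Xi\le C\delta N.$$
\end{lem}
\begin{proof}
The matrix $H^0$ is similar to $S^0+iK_{\alpha_0,B}$, and $\pm K_{\alpha_0,B}\le\Gamma$ by \eqref{eta}. So Lemma \ref{mat} gives $\Psi\ge0$.

Let $P_y$ be the Poisson kernel. If $\mathrm{Im}\,\lambda\ge0$, then
$$\int P_y(\theta-t)\log|\lambda-t|\,dt=\log|\lambda-\theta+iy|.$$
This applies to all eigenvalues of $S^0+i\Gamma$ and of $H^0$. With $Z=(D-\theta+iy)^{-1}$ we obtain
$$(P_y*\Psi)(\theta)=\log|\det(1+(A'_{\alpha_0,B}+i\Gamma)Z)|-\log|\det(1+A_{\alpha_0,B}Z)|.$$
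If $\|Y\|\le1/2$, then $\big|\log|\det(1+Y)|-\mathrm{Re}\,\tr\,Y\big|\le\|Y\|_{HS}^2$. For large $y$ this applies to both determinants, and $\|Z\|_{HS}^2\le CN/y$ by \eqref{cols}. The matrix $Z$ is diagonal, and $A'_{\alpha_0}-A_{\alpha_0}$ has zero diagonal. Hence
$$(P_y*\Psi)(\theta)\le\sum_{n\in B}\frac{\Gamma(n,n)\,y}{(D(n)-\theta)^2+y^2}+\frac{CN}y\le N\Big(\pi\eta(v+2\kappa)+\frac Cy\Big).$$
Fix $y$ so that the right side is at most $\pi\eta(v+\frac52\kappa)N$.

Let $\Theta'$ be the $\sqrt{Ly}$-neighborhood of $\Theta$. Then $P_y*1_{\Theta'}\ge1-\sqrt{y/L}$ on $\Theta$. Since $\Psi\ge0$,
$$\big(1-\sqrt{y/L}\big)\int_\Theta\Psi\le\int_{\Theta'}P_y*\Psi\le\big(L+2\sqrt{Ly}\big)\,\pi\eta\big(v+\tfrac52\kappa\big)N.$$
This gives the first estimate once $L$ is large.

By min-max, any unit interval contains at most $CN$ of the $\lambda_k$. An eigenvalue within distance $1$ of $\Theta$ contributes at most $\pi\delta$ to $\int_\Theta\Xi$. An eigenvalue at distance $s\ge1$ contributes at most $L\delta^2s^{-2}$. Summing gives the second estimate.
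\end{proof}

\begin{thm}\label{one}
Let $T$ be large, $E_0\in\R$ and $T^{1/4}\le|R|\le T^{3/2}$. Divide an interval $I'\subset I$ of length $L/|R|$ into $M$ equal parts. Then at least $pM$ of the parts $I''$ have the following property: $B(R)$ is a barrier for every $(\alpha,E)$ with $\alpha\in I''$ and $|E-E_0|\le1/M$.
\end{thm}
\begin{proof}
Let $\alpha_0$ be the center of $I'$. The map $\theta(\alpha)=E_0-(\alpha-\alpha_0)R$ sends $I'$ onto an interval $\Theta$ of length $L$. By Lemma \ref{avg} and Markov's inequality, the set of $\theta\in\Theta$ with
\begin{equation}\label{good}
\Psi(\theta)\le\frac{1+q}2\,\eta N,\qquad\Xi(\theta)\le\sqrt\delta\,N
\end{equation}
has measure at least $\frac{1-q}{1+q}L-C\sqrt\delta\ge pL$. So at least $pM$ parts $I''$ contain a point $\alpha_*$ such that $\theta_*=\theta(\alpha_*)$ satisfies \eqref{good}.

Fix such a part. Let $\alpha\in I''$ and $|E-E_0|\le1/M$, and suppose that $E$ is nonresonant for $B$. Put
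$$\tilde H=H_{\alpha,B}-E,\qquad\tilde S=(\alpha X_1+X_2+A'_\alpha)_B-E.$$
On $B$ we have
$$(\alpha n_1-E)-(\alpha_0n_1-\theta_*)=(\alpha-\alpha_0)(n_1-R)+(\alpha-\alpha_*)R+E_0-E=O(1/M).$$
Also $|\alpha-\alpha_0|\le LT^{-1/4}$. Thus \eqref{sr} and \eqref{eta} give, for large $T$,
\begin{equation}\label{close}
\|\tilde H-(H^0-\theta_*)\|+\|\tilde S-(S^0-\theta_*)\|\le C/M,\qquad\pm K_{\alpha,B}\le\Gamma.
\end{equation}
Since $\tilde S+iK_{\alpha,B}=e^{\eta X_1}\tilde He^{-\eta X_1}$, Lemma \ref{mat} yields
\begin{equation}\label{split}
\|e^{\eta X_1}G_Be^{-\eta X_1}\|\le\frac3{\eta\kappa}\cdot\frac{|\det(\tilde S+i\Gamma)|}{|\det(\tilde H+i\delta)|}\cdot\frac{|\det(\tilde H+i\delta)|}{|\det\tilde H|}.
\end{equation}

For the first ratio we use the inequality
$$\log|\det(Y+Y')|\le\log|\det Y|+\|Y'\|\,\|Y^{-1}\|_1$$
with $Y=S^0-\theta_*+i\Gamma$ and with $Y=\tilde H+i\delta$. In both cases $\|Y^{-1}\|\le C/\delta$ and $\|Y-(D-\theta_*+i)\|\le C$. The resolvent identity and \eqref{cols} then give $\|Y^{-1}\|_1\le C\delta^{-1}N\log T$. By \eqref{close},
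$$\log\frac{|\det(\tilde S+i\Gamma)|}{|\det(\tilde H+i\delta)|}\le\log\frac{|\det(S^0-\theta_*+i\Gamma)|}{|\det(H^0-\theta_*+i\delta)|}+\frac{CN\log T}{M\delta}\le\Psi(\theta_*)+\frac{CN}{\log T}.$$

For the second ratio, let $x_k$ be the eigenvalues of $\tilde H$ and put $u_k=\delta^2/x_k^2$. Nonresonance gives $u_k\le T^{40}$. By \eqref{close} we may order the eigenvalues so that $|x_k-(\lambda_k-\theta_*)|\le\delta$. Hence $\sum_ku_k/(1+u_k)\le3\,\Xi(\theta_*)$. Using $\log(1+u)\le\frac u{1+u}(1+\log(1+u))$ and \eqref{good}, we get
$$\log\frac{|\det(\tilde H+i\delta)|}{|\det\tilde H|}=\frac12\sum_k\log(1+u_k)\le C\sqrt\delta\,N\log T=\frac{CN}{\log T}.$$

So the right side of \eqref{split} is at most $C\exp((\eta-2\gamma)N+CN/\log T)$. For large $T$ this implies \eqref{bar}.
\end{proof}

\section{Elimination of resonances and proof of Theorems \ref{mthm} and \ref{gthm}}

Fix $0<\epsilon<1/10$ and consider three windows of scales,
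$$\mathcal W_1=[T^{1/4},T^{1/3}],\qquad\mathcal W_2=[T^{1-2\epsilon},T^{1-\epsilon}],\qquad\mathcal W_3=[T^{4/3},T^{3/2}].$$
A box is \textit{inner} if $|n_1|\le2T^{1/3}$ on it. It is \textit{outer} if $n_1\ge T^{1/2}$ on it, or if $n_1\le-T^{1/2}$ on it.

\begin{thm}\label{elim}
For almost every $\alpha\in I$ there is $T_0$ such that the following holds for all $T\ge T_0$ and all $|E|\le(\log T)^2$.
\begin{enumerate}
\item[(a)] Each of the six sets $\pm\mathcal W_i$ contains an $R$ such that $B(R)$ is a barrier for $(\alpha,E)$.
\item[(b)] Either $E$ is nonresonant for every inner box, or it is nonresonant for every outer box.
\end{enumerate}
\end{thm}
\begin{proof}
Fix $E_0$, a window $[T^a,T^b]$ and a sign. The window contains $|R_j|$ for
$$R_j=\pm\lceil T^a\rceil M^j,\qquad 0\le j<k,\qquad\text{where }k\ge c\log T/\log\log T.$$
Cover $I$, up to a remainder of length at most $LT^{-1/4}$, by non-overlapping intervals of length $L/|R_0|$. Apply Theorem \ref{one} with $R=R_0$ to each of them. The parts that are not given by that theorem occupy a proportion at most $1-p$. They have length $L/|R_1|$, so we may apply the theorem to each of them with $R=R_1$, and so on. Outside a set of $\alpha$ of measure at most $|I|(1-p)^k+LT^{-1/4}$, some $B(R_j)$ is therefore a barrier for all $|E-E_0|\le1/M$.

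Now let $E_0$ run over a $1/M$-net of $[-(\log T)^2,(\log T)^2]$. We find that (a) fails for some $E$ only on a set of $\alpha$ of measure at most
$$C(\log T)^8\exp(-c\log T/\log\log T).$$

For (b), let $\lambda_j(\alpha)$ and $\lambda'_k(\alpha)$ be the ordered eigenvalues of $H_\alpha$ in an inner box and in an outer box. By min-max and \eqref{sr}, the difference $\lambda_k'-\lambda_j$ is monotone, with slope of modulus at least $T^{1/2}-2T^{1/3}-C\ge1$. Hence
$$\mes\{\alpha:|\lambda'_k(\alpha)-\lambda_j(\alpha)|<2T^{-20}\}\le4T^{-20}.$$
There are at most $CT^4$ boxes, each with at most $CT^5$ eigenvalues. So (b) fails for some $E$ only on a set of measure at most $CT^{-2}$.

Both bounds are summable over the powers $T$ of $2$, and the Borel--Cantelli lemma applies.
\end{proof}

\begin{lem}\label{two}
Let $T$ be large and $|E|\le(\log T)^2$. Let $B_-$ and $B_+$ be disjoint barriers for $(\alpha,E)$, with $B_-$ on the left, and let $N_0$ be the smaller of their widths. Let $\Lambda$ be the smallest box containing both. Suppose that $E$ is nonresonant for $B_-$, $B_+$ and $\Lambda$. Then every generalized eigenfunction with energy $E$ satisfies
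$$|\psi(n)|\le e^{-\gamma N_0/2}\|\psi\|_*\qquad\text{for }n\in\Lambda\setminus(B_-\cup B_+).$$
\end{lem}
\begin{proof}
Write $A=A_\alpha$ and $\Sigma=[-T^3,T^3]^2\cap\Z^2$. Let $\Sigma_-$ and $\Sigma_+$ be the parts of $\Sigma$ to the left and to the right of $\Lambda$. The equation gives
\begin{equation}\label{poisson}
1_\Lambda\psi=-G_\Lambda A(1_{\Sigma_-}+1_{\Sigma_+}+1_{\Sigma^c})\psi.
\end{equation}
We have $\|G_\Lambda\|\le T^{20}$ and $\|1_\Sigma\psi\|\le CT^6\|\psi\|_*$.

Let $m\notin\Sigma$. If $|m_1|\le\tau|m|$, then $|\alpha m_1+m_2-E|\ge|m|/4$ and Lemma \ref{forb} applies. Otherwise $\dist(m,\Lambda)\ge\tau|m|/2$. In both cases $|A(n,m)\psi(m)|\le Ce^{-c|m|}\|\psi\|_*$ for all $n\in\Lambda$. So the term with $\Sigma^c$ in \eqref{poisson} has norm at most $e^{-cT^3}\|\psi\|_*$.

Let $\Lambda'=\Lambda\setminus B_+$. The resolvent identity $G_\Lambda1_{B_+}=G_{B_+}-G_\Lambda1_{\Lambda'}AG_{B_+}$ gives
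$$1_{\Lambda'}G_\Lambda A1_{\Sigma_+}=1_{\Lambda'}G_\Lambda1_{\Lambda'}Y1_{\Sigma_+},\qquad Y=A-AG_{B_+}A.$$
Let $N$ be the width of $B_+$. By \eqref{bar}, $\|e^{-\eta X_1}Ye^{\eta X_1}\|\le Ce^{(\eta-\gamma)N}$. The sets $\Lambda'$ and $\Sigma_+$ are separated by $N$ columns, so $\|1_{\Lambda'}Y1_{\Sigma_+}\|\le Ce^{-\gamma N}$. The term with $\Sigma_-$ is estimated in the same way, using $B_-$.

Altogether, $|\psi(n)|\le(CT^{26}e^{-\gamma N_0}+e^{-cT^3})\|\psi\|_*$. The lemma follows because $T^{1/5}\le N_0\le T^2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{gthm}]
Let $\alpha$ be as in Theorem \ref{elim} and let $T$ be large. We claim that every generalized eigenfunction with $|E|\le(\log T)^2$ satisfies at least one of
\begin{align}
|\psi(m)|&\le e^{-T^{1/5}}\|\psi\|_*&&\text{for all }|m|\le T^{1/5},\label{alt1}\\
|\psi(n)|&\le e^{-T^{1-3\epsilon}}\|\psi\|_*&&\text{for all }T\le|n|\le2T.\label{alt2}
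\end{align}
If $E$ is nonresonant for all inner boxes, apply Lemma \ref{two} to barriers from $-\mathcal W_1$ and $\mathcal W_1$. This gives \eqref{alt1}.

Otherwise $E$ is nonresonant for all outer boxes. Let $T\le|n|\le2T$. If $|n_1|\le\tau|n|$, then \eqref{alt2} at $n$ follows from Lemma \ref{forb}. If $|n_1|>\tau|n|$, then $n$ lies between barriers from $\pm\mathcal W_2$ and $\pm\mathcal W_3$, where the sign is that of $n_1$. Their widths are at least $T^{1-2\epsilon}/(2M)$, so Lemma \ref{two} gives \eqref{alt2}. The claim is proved.

For a fixed $\psi$, \eqref{alt1} fails for all large $T$, because $\psi\ne0$. So \eqref{alt2} holds for all large $T$. Letting $\epsilon\to0$ along a sequence, we obtain (L1) for almost every $\alpha$.

To prove (L2), let $\{\psi_j\}$ be an orthonormal basis of eigenfunctions, with eigenvalues $E_j$. Let $T\le|n|\le2T$ and $|m|\le\tau(\log T)^2$. Use the claim when $|E_j|\le(\log T)^2$, and Lemma \ref{forb} at $m$ when $|E_j|>(\log T)^2$. In both cases
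$$|\psi_j(m)\psi_j(n)|\le Ce^{-c(\log T)^2}\|\psi_j\|_*^2.$$
By \eqref{onb}, $\sup_t|e^{-itH_\alpha}(n,m)|\le Ce^{-c(\log T)^2}$. For the remaining $m$ we bound the kernel by $1$. Thus, for exponentially decaying $\phi$,
$$\sup_t|(e^{-itH_\alpha}\phi)(n)|\le C_{\alpha,\phi}\exp(-c_\phi(\log\langle n\rangle)^2),$$
which implies (L2).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{mthm}]
It suffices to consider a compact arc of the circle on which $|F_2|>4$, or on which (ii) holds. The case $|F_1|>4$ follows by exchanging the coordinates. On such an arc, $F$ is a smooth function of $\alpha=F_1/F_2$.

If $|F_2|>4$, then $H/F_2=H_\alpha$ with $A_\alpha=(\Delta+W)/F_2$. By the Example $v<1/\pi$, so Theorem \ref{gthm} applies.

Now assume (ii). Let $S_1,S_2$ be the unit shifts, with $[X_j,S_j]=S_j$. Put $\Delta_j=S_j+S_j^*$ and $U=\exp\sum_j(S_j-S_j^*)/F_j$. Then $U$ is a short range unitary, and $U^*X_jU=X_j+\Delta_j/F_j$. Hence $UHU^*/F_2=H_\alpha$ with $A_\alpha=UWU^*/F_2$, and this family satisfies \eqref{sr}. Moreover,
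$$J_\alpha=\frac i{F_1F_2}\,U[\Delta_1,W]U^*,\qquad|J_\alpha|(n,n)\le\frac{\|[\Delta_1,W]U^*\delta_n\|}{|F_1F_2|}.$$
The entries of $[\Delta_1,W]$ are the horizontal differences of $W$, with at most two in each row. Therefore $v\le2\omega(W)/\min|F_1F_2|<1/\pi$, where the minimum is taken over the arc. Theorem \ref{gthm} applies again, and conjugation by $U$ preserves (L1) and (L2).
\end{proof}

\section{Proof of Theorem \ref{sharp}}

\subsection{Failure of exponential decay}
Let $t=1/10$. Let $r_2<r_3<\cdots$ be rapidly increasing even integers, and put $R_j=jr_j<r_{j+1}$ and $\mathcal B_j=[0,1]\cap(2/r_j)\Z$. For $\beta\in\mathcal B_j$, consider the path
$$n^{(k)}=(k,-\lfloor\beta k\rfloor),\qquad r_j\le k\le R_j.$$
These paths are pairwise disjoint. On each path set
$$A(n^{(k)},n^{(k+1)})=t,\qquad A(n^{(k)},n^{(k)})=\lfloor\beta k\rfloor-\beta k,\qquad A(0,n^{(r_j)})=e^{-r_j}.$$
Extend $A$ symmetrically, and let all other entries vanish. Then $A$ is short range. If $r_2$ is large, then $v\le\|J\|<1/\pi$ and $\|H_\alpha\delta_0\|<t/2$. By Theorem \ref{gthm}, for almost every $\alpha$ there is an eigenfunction with $\psi(0)\ne0$ and $|E|\le t/2$.

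Let $\Omega_j$ be the $t/(2R_j)$-neighborhood of $\mathcal B_j$. Its density is $t/(2j)$. Choose $r_j$ so large that $\Omega_j$ fills at least a proportion $t/(4j)$ of each of the intervals into which $\Omega_2,\dots,\Omega_{j-1}$ cut $[0,1]$. Since $\sum1/j=\infty$, almost every $\alpha\in[0,1]$ lies in infinitely many $\Omega_j$.

Suppose that $\beta\in\mathcal B_j$ and $|\alpha-\beta|\le t/(2R_j)$. On the corresponding path put $z_k=\psi(n^{(k)})$, $z_{r_j-1}=e^{-r_j}\psi(0)/t$ and $z_{R_j+1}=0$. The eigenvalue equation becomes
$$z_{k+1}+z_{k-1}+a_kz_k=0,\qquad a_k=((\alpha-\beta)k-E)/t.$$
The $k$th step preserves the form $|z|^2+|z'|^2+a_k\mathrm{Re}\,z\overline{z'}$ on consecutive pairs. The sequence $a_k$ is monotone and $|a_k|\le1$. So these forms are uniformly positive definite and have bounded total variation. It follows that $|z_k|^2+|z_{k-1}|^2$ changes at most by a bounded factor along the path. Hence
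$$|\psi(n^{(R_j)})|\ge c\,e^{-R_j/j}|\psi(0)|.$$
Since $|n^{(R_j)}|=R_j$, this proves (a).

\subsection{Continuous spectrum for large $v$}
We use the Wilson basis of Daubechies, Jaffard and Journ\'e \cite{djj}. They construct a function $g$ such that $g$ and $\hat g$ decay exponentially, and such that the following functions form an orthonormal basis of $L^2(\R)$:
\begin{itemize}
\item $g(x-k/2)$, for $k$ even (we assign these the index $l=0$);
\item $\sqrt2\,g(x-k/2)\cos2\pi lx$, for $l\ge1$ and $k+l$ even;
\item $\sqrt2\,g(x-k/2)\sin2\pi lx$, for $l\ge1$ and $k+l$ odd.
\end{itemize}
Denote them by $e_n$, with $n=(l+1,k)$. This identifies $L^2(\R)$ with $\ell^2(\mathcal N)$, where $\mathcal N\subset\{n_1\ge1\}$ is the index set. Let $\xi$ be the Fourier variable, with kernel $e^{-2\pi ix\xi}$, and put
$$\bx=2x=\frac i\pi\partial_\xi,\qquad\mu=(1+\xi^2)^{1/2}.$$

Let $\cO_s$ be the class of matrices on $\mathcal N$ with $|Y(n,m)|\le Cn_1^se^{-c|n-m|}$. It is closed under adjoints, and $\cO_s\cO_{s'}\subset\cO_{s+s'}$. We claim that
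\begin{equation}\label{symb}
\bx-X_2\in\cO_0,\qquad\mu^s-X_1^s\in\cO_{s-1}\quad(s=\pm\tfrac12,\ 1).
\end{equation}
Indeed, $\hat g$ is bounded and holomorphic in a strip. By the two constants theorem, it decays exponentially in a narrower strip. For $m=(l+1,k)$, the function $\hat e_m$ is a bounded linear combination of the two functions $\hat g(\xi\mp l)e^{-\pi ik\xi}$. In a narrow strip, for either sign,
$$|\mu^s-m_1^s|\le Cm_1^{s-1}(1+|\xi\mp l|)^3.$$
Now shift the contour in each term of $\langle e_n,(\mu^s-m_1^s)e_m\rangle$. The shift gives a factor $e^{-c|n_2-m_2|}$, and the decay of $\hat g$ gives a factor $e^{-c|n_1-m_1|}$. The same argument applies to $(\bx-m_2)e_m$, which has the form of $e_m$ with $g$ replaced by $2xg$. This proves \eqref{symb}.

Put $V=\mu^{-1/2}X_1^{1/2}$. By \eqref{symb}, $V^{\pm1}-1\in\cO_{-1}$. Also $V^*\mu V=X_1$. Define $\tilde A=V^*\bx V-X_2$ and $D=\alpha X_1+X_2$. Then
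\begin{equation}\label{model}
D+\tilde A=V^*(\alpha\mu+\bx)V,\qquad|\tilde A(n,m)|\le C(1+|n_2|/n_1)e^{-c|n-m|}.
\end{equation}
Let $\chi$ be the projection onto the cone $\mathcal C=\{n\in\mathcal N:|n_2|\le4n_1\}$. Set $A=\chi\tilde A\chi$, extended by zero to $\Z^2$. It is self-adjoint, short range and independent of $\alpha$. The subspace $\ell^2(\mathcal C)$ reduces $H_\alpha$. Fix $|\alpha|\le1$, and denote the restriction by $H_{\mathcal C}$.

\smallskip
\textit{Step 1: $H_{\mathcal C}$ has finitely many eigenvalues near $0$, counted with multiplicity.}
Let $H_{\mathcal C}\psi=E\psi$ with $\psi\in\ell^2(\mathcal C)$ and $|E|\le1$. Then
$$(D+\tilde A-E)\psi=f,\qquad f=(1-\chi)\tilde A\psi.$$
Let $n\notin\mathcal C$. If $|m_2|\ge2m_1$, then Lemma \ref{forb} gives $|\psi(m)|\le Ce^{-c|m|}\|\psi\|_*$. If $|m_2|<2m_1$, then $|n-m|\ge c(|n|+|m|)$. Hence $|f(n)|\le Ce^{-c|n|}\|\psi\|_*$.

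By \eqref{model}, the function $\phi=V\psi\in L^2(\R)$ satisfies
$$(\alpha\mu+\bx-E)\phi=w,\qquad w=E\big((V^*)^{-1}-V\big)\psi+(V^*)^{-1}f.$$
This holds in the sense of distributions, since Schwartz functions have rapidly decreasing coefficients in the basis $\{e_n\}$. We have $\mu\in\cO_1$ and $(V^*)^{-1}-V\in\cO_{-1}$. Therefore
$$\|\mu w\|\le C|E|\,\|\psi\|+C\|\psi\|_*.$$
In the variable $\xi$ the equation is a first order ODE. Multiplying $\hat\phi$ by a unimodular integrating factor, we obtain $u\in L^2$ with $|u'|=\pi|\hat w|$. Hardy's inequality $\|u\|\le2\|\xi u'\|$ now gives
$$\|\psi\|\le C\|\phi\|\le C|E|\,\|\psi\|+C\|\psi\|_*.$$
For small $|E|$ we conclude that $\|\psi\|\le C\|\psi\|_*$. By \eqref{onb}, an orthonormal system of such eigenfunctions is finite.

\smallskip
\textit{Step 2: $0$ is in the essential spectrum of $H_{\mathcal C}$.}
Take $\zeta\in C_c^\infty(1,2)$ with $\|\zeta\|=1$, and set
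$$\hat\phi_R(\xi)=R^{-1/2}\zeta(\xi/R)\exp\Big(i\pi\alpha\int_0^\xi\mu\Big),\qquad\psi_R=V^{-1}\phi_R.$$
As $R\to\infty$, we have $\psi_R\to0$ weakly and $\|\psi_R\|\ge c$. Also $\|(\alpha\mu+\bx)\phi_R\|\to0$, so $\|(D+\tilde A)\psi_R\|\to0$.

The operators $\alpha\mu+\bx-D$ and $[D,V^{-1}]$ are bounded, so $\|D\psi_R\|\le C$. Outside $\mathcal C$ we have $|D(n)|\ge\frac34|n|$. Together with the weak convergence, this gives $\|(1-\chi)\psi_R\|\to0$. Finally, $\chi\tilde A$ is bounded by \eqref{model}, so
$$H_{\mathcal C}\chi\psi_R=\chi(D+\tilde A)\psi_R-\chi\tilde A(1-\chi)\psi_R\to0.$$
Thus $\chi\psi_R$ is a Weyl sequence. Steps 1 and 2 together prove (b).

\subsection{Higher dimensions}
Let $A^\flat$ be the operator from (b), and let $s>0$ be small. Cover $I$ by finitely many intervals $[a_\nu-s,a_\nu+s]$, $\nu=1,2,\dots$. Since $F_3/F_2$ is irrational, there is $m$ such that any $m$ consecutive multiples of $F_3$ are $s/3$-dense modulo $F_2$. For each $\nu$ and each $(k,j)\in\Z^2$, choose a site $\iota_\nu(k,j)=(k,n_2,n_3,0,\dots,0)$ with $\nu m\le n_3<(\nu+1)m$ and
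$$e_\nu(k,j):=a_\nu k+F_2n_2+F_3n_3-sj\in[-s/3,s/3].$$
The maps $\iota_\nu$ are injective and Lipschitz, and their images are disjoint.

On the image of $\iota_\nu$, let $A$ be the copy of $sA^\flat-e_\nu$, and let all other entries of $A$ vanish. Then $A$ is short range. The maps $\iota_\nu$ preserve the first coordinate, so $\|A\|+\|[X_1,A]\|\le Cs$ with an absolute constant $C$. On the image of $\iota_\nu$, the operator $F\cdot X+A$ is unitarily equivalent to
$$s\Big(\frac{F_1-a_\nu}s\,X_1+X_2+A^\flat\Big).$$
By (b), this operator has continuous spectrum whenever $|F_1-a_\nu|\le s$. Taking $s\le\epsilon/C$ proves (c). \qed

\end{document}
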